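# Convex Fourier multipliers with lacunary sides and sampling expansions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sampling expansions generated by band-limited functions with discontinuous Fourier transform are considered. Their behaviour in $L_p$ depends on whether the indicator of the spectrum is a Fourier multiplier. We prove that the indicator of a planar convex set is a multiplier in $L_p$ for all $1<p<\infty$ whenever the directions of its sides form a lacunary set of finite order. Nothing is assumed about the lengths or positions of the sides. The proof is based on a two-parameter Littlewood–Paley inequality along convex polygonal lines. As applications, a sampling theorem for differential expansions and a two-sided error estimate for falsified expansions are obtained.

## 1. Introduction

Kotel'nikov's formula recovers a band-limited function from its values on a lattice. It remains valid in $L_p$, $1<p<\infty$, because the indicator of an interval is a Fourier multiplier. Kolomoitsev, Krivoshein and Skopina [11] investigated the expansions $\sum_k c_k\varphi(M^jx+k)$ with a matrix dilation $M$. Here $c_k$ is either a value of a differential operator applied to $f$ (differential expansions) or a randomized local average of $f$ (falsified expansions). They admitted functions $\varphi$ whose Fourier transform is smooth on a parallelepiped and vanishes outside it. Their $L_p$-analysis of this case starts from the inequalities
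$$
\Big(\sum_k|\langle f,\varphi(\cdot+k)\rangle|^p\Big)^{1/p}\le C\|f\|_p,\qquad
\Big\|\sum_k c_k\varphi(\cdot+k)\Big\|_p\le C\|c\|_{\ell_p}. \tag{1}
$$
Kolomoitsev and Skopina [12] later developed the theory in terms of Fourier multipliers. Matei, Meyer and Ortega-Cerdà [15] linked stable lattice sampling to the multiplier property of the spectrum. So one needs to know which sets can replace the parallelepiped.

For convex sets this is a classical problem. A polygon with finitely many sides is a multiplier for all $1<p<\infty$, while C. Fefferman [6] proved that the disc is a multiplier only for $p=2$. Córdoba and R. Fefferman [4] connected polygons having infinitely many sides with directional maximal operators; see also [8]. These operators are bounded for lacunary directions (Nagel, Stein and Wainger [16]) and for lacunary sets of finite order (Sjögren and Sjölin [19]). They are unbounded for all other sets, by Bateman's theorem [2] in the corrected form of Kroc, Lee and Pramanik [13].

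These results produce multipliers when the sides are in a special position. In [4] the vertices have dyadic abscissae, and in the paper of Córdoba and Rogers [5] the polygon is circumscribed about a circle. In both cases a classical Littlewood–Paley decomposition, into strips or sectors, separates the sides. If the lengths of the sides are arbitrary, the projection of the vertices on a coordinate axis can be any finite set, and this method does not apply. The difficulty is a two-parameter relative of the problem of Hare and Klemes [9] on rearranged lacunary intervals; for the one-dimensional theory see [1].

We remove all restrictions on the position of the sides, in the full range of $p$. Let $T_S$ denote the Fourier multiplier with symbol $1_S$.

**Theorem 1.** *Let $\Omega$ be a lacunary set of directions of finite order, and let $1<p<\infty$. Suppose $K\subset\mathbb R^2$ is an intersection of half-planes whose boundary lines have directions in $\Omega$. Then*
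$$\|T_Kf\|_p\le C\|f\|_p,$$
*where $C$ depends only on $\Omega$ and $p$.*

Thus boundedness of the directional maximal operator always implies boundedness of the convex multiplier. We do not know whether the converse holds.

To prove the theorem we add up the frequency pieces of a function in order of increasing size. Two neighbouring groups of pieces interact through an oscillation whose frequency identifies their place on the boundary. Before they are joined, the left group is damped at a rate given by the size of the right one. The energy removed in this way pays for the interaction. The removed parts are then estimated with the help of the Carleson–Sjölin theorem.

Section 2 contains notation and the known results that we use. In Section 3 we state the Littlewood–Paley inequality, deduce Theorem 1 from it, and construct the damped sums. Sections 4 and 5 complete the proof. Section 6 deals with sampling expansions, and Section 7 contains examples.

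## 2. Notation and basic facts

The spectrum of a function is the support of its Fourier transform. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ for a two-sided estimate. Constants may always depend on $\Omega$ and on the Lebesgue exponents.

**Definition 2.** A bounded set $\Omega\subset\mathbb R$ has *order $0$* if it has at most one point. It has *order at most $n$* if there is $\sigma\in\mathbb R$ such that $\Omega\cap I$ has order at most $n-1$ for every interval $I$ with $|I|\le\operatorname{dist}(\sigma,I)$. A set of directions is *lacunary of finite order* if its slopes lying in $[-1,1]$, and its reciprocal slopes lying in $[-1,1]$, form sets of finite order.

The point $\sigma$ can be moved to the nearest point of the closed convex hull of $\Omega$. Subsets and finite unions of sets of finite order have finite order. Finite order amounts to finiteness of the splitting number of [2, 13], so these are exactly the sets with bounded directional maximal operator.

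**The tree of directions.** Fix $\Omega\subset[-1,1]$ of order at most $n$. A node $\tau$ of depth $m\le n$ consists of an interval $I_\tau$, a nonempty set $\Omega_\tau\subset I_\tau$ of order at most $n-m$, and a point $\sigma_\tau$ in its closed convex hull, chosen as in Definition 2 if $m<n$. For the root, $I_\tau=[-1,1]$ and $\Omega_\tau=\Omega$. The *$\tau$-coordinates* are
$$\xi=\xi_1,\qquad \eta=(\xi_2-\sigma_\tau\xi_1)/(10|I_\tau|),$$
and $z=(x,y)$ are the dual space coordinates. In these coordinates the slopes from $\Omega_\tau$ lie in $[-\frac1{10},\frac1{10}]$. The children of $\tau$ correspond to the slope intervals
$$\pm2^{-k}\big[1+\tfrac{i}{100},\,1+\tfrac{i+1}{100}\big),\qquad 0\le i<100, \tag{2}$$
that meet $\Omega_\tau$. Each child inherits its part of $\Omega_\tau$.

Let $\mathcal M_\tau$ be the strong maximal operator in the $\tau$-coordinates, and let $\mathcal M=\sup_\tau\mathcal M_\tau$. By induction the set of all $\sigma_\tau$ has finite order. Hence $\mathcal M$ is bounded in $L_p$, $p>1$ (see [19, 13]). Rubio de Francia's majorant $\mathcal Rh=\sum_{k\ge0}(2\|\mathcal M\|_p)^{-k}\mathcal M^kh$ of $h\ge0$ satisfies
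$$\mathcal Rh\ge h,\qquad \|\mathcal Rh\|_p\le2\|h\|_p,\qquad \mathcal M\mathcal Rh\le 2\|\mathcal M\|_p\,\mathcal Rh .$$
This yields the usual extrapolation principle.

**(E)** Suppose sublinear operators $A_\tau$ are bounded in $L_2(w)$ for every product $A_2$ weight $w$ in the $\tau$-coordinates, with a bound depending only on the $A_2$ constant. Then
$$\Big\|\big(\sum|A_\tau f_\tau|^2\big)^{1/2}\Big\|_p\lesssim\Big\|\big(\sum|f_\tau|^2\big)^{1/2}\Big\|_p,\qquad 1<p<\infty.$$

Indeed, for $p>2$ one applies $\mathcal R$ to the dual function. For $p<2$ one uses the weight $(\mathcal Rh)^{p-2}$ with $h=(\sum|f_\tau|^2)^{1/2}$.

We need the following known results. The constants depend on the weight only through its Muckenhoupt constant.

**(A)** ([14]) The strong maximal operator, projections to rectangles, smooth Littlewood–Paley square functions, and multipliers with $|\xi^k\eta^l\partial_\xi^k\partial_\eta^lm|\le C_{kl}$ are bounded in $L_2(w)$ for product $A_2$ weights.

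**(B)** ([18, 10]; with weights, [3]) If $2<r<\infty$ and $w$ is a product $A_{r/2}$ weight, then $\|(\sum_Q|T_Qf|^2)^{1/2}\|_{L_r(w)}\lesssim\|f\|_{L_r(w)}$ for every family of disjoint rectangles $Q$ with sides parallel to the axes.

**(C)** ([17, 20]; with weights, [7]) If $|\eta^km^{(k)}(\eta)|\le C_k$, then $f\mapsto\sup_{c\in\mathbb R}|m(D-c)f|$ is bounded in $L_2(\mathbb R,w)$ for $w\in A_2$.

Fix a smooth symbol $\Gamma$, homogeneous of degree zero, that equals $1$ for $|\eta|\le|\xi|/4$ and $0$ for $|\eta|\ge|\xi|/2$. Let $V_\tau$ be the result of applying this multiplier to $V$ in the $\tau$-coordinates. The cones of the children of $\tau$ lie where the symbol of $\tau$ equals $1$, and signed sums of their symbols satisfy the condition in (A). Khintchine's inequality, (E) and induction on the depth give
$$\Big\|\big(\sum_\tau|V_\tau|^2\big)^{1/2}\Big\|_p\lesssim\|V\|_p. \tag{3}$$

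**Tempered functions.** A function $h\ge0$ is *tempered at scale $(\varkappa,\ell)$, with exponent $k$,* if
$$h(z')\lesssim h(z)(1+\varkappa|x-x'|)^k(1+\ell|y-y'|)^k.$$
It is *$y$-tempered at scale $\ell$* if this holds for $x=x'$.

Fix kernels $\omega^{(i)}\approx(1+|\cdot|)^{-100i}$ on $\mathbb R$ with integral $1$ and spectrum in $[-1,1]$. Let $\langle h\rangle^{(i)}_{\varkappa,\ell}$ be the convolution of $h$ with $\varkappa\ell\,\omega^{(i)}(\varkappa x)\omega^{(i)}(\ell y)$, and let $\langle h\rangle^{(i)}_\ell$ be the convolution in $y$ only. The index $i=1$ is omitted. These averages are tempered, respectively $y$-tempered, with exponent $100i$.

Three elementary facts are used without comment.

- If the spectrum of $f$ lies in a rectangle with sides $O(\varkappa)$ and $O(\ell)$, then $|f|^2\lesssim\langle|f|^2\rangle_{\varkappa,\ell}$.
- If $\rho$ is tempered at scale $(\varkappa,\ell)$ with exponent at most $100i-2$, then $\int\langle h\rangle^{(i)}_{\varkappa,\ell}\,\rho\lesssim\int h\rho$. The same holds in $y$ alone.
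- Smooth bump multipliers in $\eta$ of width $\gtrsim\ell$ are bounded in $L_2(\rho)$ if $\rho$ is $y$-tempered at scale $\ell$.

**Windows.** Fix a real $\psi\in C^\infty$ supported in $[-1,1]$ with $\sum_k\psi^2(\cdot-k)=1$. Fix an integer $j_0$ and set $\ell_t=2^{j_0+12t}$. A *window* $J$ of level $t$ is given by its centre $c_J\in\ell_t\mathbb Z$. Let $\psi_J$ be the multiplier with symbol $\psi((\eta-c_J)/\ell_t)$.

The next lemma is a variant of the IMS localization formula.

**Lemma 3.** *Let $\rho,\rho'$ be $y$-tempered at scale $\ell=\ell_t$, and let $|\partial_y\rho|\le\ell\rho'$. Then, summing over the windows of level $t$,*
$$\Big|\sum_J\int|\psi_Jf|^2\rho-\int|f|^2\rho\Big|\lesssim\int|f|^2\rho'.$$
*For every $\rho$ that is $y$-tempered at scale $\ell$, the Bessel inequalities*
$$\sum_J\int|\psi_Jf|^2\rho\lesssim\int|f|^2\rho,\qquad \int\Big|\sum_J\psi_Jf_J\Big|^2\rho\lesssim\sum_J\int|f_J|^2\rho$$
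*hold.*

**Proof.** Fix $x$ and rescale to $\ell=1$. By Poisson summation,
$$\sum_J\int|\psi_Jf|^2\rho=\sum_{k\in\mathbb Z}\int f(u)\overline{f(u+k)}\int\check\psi(y-u)\overline{\check\psi(y-u-k)}\rho(y)\,dy\,du.$$
The inner integral equals $\delta_{k0}\rho(u)$ up to $\rho'(u)$ times a rapidly decreasing function of $k$. The Cauchy–Schwarz inequality gives the first claim. The others follow on replacing $\rho$ by a comparable smooth average, and by duality. $\Diamond$

**Lemma 4.** *Let $b>1$, and define in the $\tau$-coordinates*
$$(W_\tau g)^2=\sup_{c\in\mathbb R}\sum_t\ \sum_{5\ell_t\le|c_I-c|\le10b\ell_t}|\psi_Ig|^2,$$
*where $I$ has level $t$. Then $\|(\sum_\tau(W_\tau g_\tau)^2)^{1/2}\|_p\lesssim_b\|(\sum_\tau|g_\tau|^2)^{1/2}\|_p$ for $1<p<\infty$.*

**Proof.** Take $m\in C_c^\infty(\mathbb R\setminus\{0\})$ equal to $1$ for $4\le|\eta|\le 11b$, and put $m_u(\eta)=m(\eta)e^{2\pi iu\eta}$. Fourier inversion for $\psi$ gives
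$$|\psi_Ig|\le\int|\widehat\psi(u)|\,\big|m_u\big((D_y-c)/\ell_t\big)g\big|\,du$$
for each $I$ in the sum. It remains to apply (C) to the symbols $\sum_t\pm m_u(\eta/\ell_t)$, whose constants grow polynomially in $u$, and then Khintchine's inequality and (E). $\Diamond$

## 3. Littlewood–Paley inequality along convex polygonal lines

Fix a depth $m<n$. For finitely many nodes $\tau$ of this depth, let $\gamma=\gamma_\tau$ be the maximum of finitely many affine functions of $\xi$ with slopes in $(0,\frac1{10}]$. We usually omit the index $\tau$.

Put $\zeta=\gamma(\xi)$, and let $s(\zeta)$ be the right derivative of $\gamma$ at $\xi$. The function $s$ is nondecreasing. Let $E$ consist of $0$ and the points where $\lfloor\log_2s\rfloor$ jumps, and let $\Delta=\{(e,e):e\in E\}$. With distance measured in the maximum norm, set
$$\Sigma(\rho)=\{(\xi,\eta):\operatorname{dist}((\zeta,\eta),\Delta)\le\rho\}.$$

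Consider the maximal dyadic squares $A\times A'$ of the $(\zeta,\eta)$-plane with $\operatorname{dist}(A\times A',\Delta)\ge1000|A|$. Keep those for which $A=A'$ or $A$ lies to the left of $A'$. Let $\mathcal Q_\tau$ be the family of the rectangles $Q=\gamma^{-1}(A)\times A'$. These rectangles are disjoint and cover $\{\eta>\gamma(\xi)\}$. A rectangle of height $\ell$ lies in $\Sigma(2002\ell)$.

**Theorem 5.** *Let $2\le q<\infty$. Then*
$$\Big\|\Big(\sum_\tau\Big|\sum_{Q\in\mathcal Q_\tau}T_Qf_{\tau,Q}\Big|^2\Big)^{1/2}\Big\|_q\le C\Big\|\Big(\sum_{\tau,Q}|f_{\tau,Q}|^2\Big)^{1/2}\Big\|_q,$$
*where $C$ does not depend on the functions $\gamma_\tau$.*

The proof is unchanged if $\xi$ is replaced by $-\xi$ in every coordinate system.

**Proof of Theorem 1.** By duality, let $p=q>2$. By a limiting argument, $K$ is an intersection of finitely many half-planes. Since $T_{K\cap K'}=T_KT_{K'}$, symmetry allows us to assume that all of them have the form $\{\xi_2>\omega\xi_1+c\}$ with $\omega\in\Omega\subset[-1,1]$.

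Set $\mathcal S_\tau f=(\sum_{Q\in\mathcal Q_\tau}|T_Qf|^2)^{1/2}$. Applying (B) with the majorant $\mathcal R$ of a dual function, we get
$$\Big\|\big(\sum_\tau(\mathcal S_\tau f_\tau)^r\big)^{1/r}\Big\|_{q_1}\lesssim\Big\|\big(\sum_\tau|f_\tau|^r\big)^{1/r}\Big\|_{q_1} \tag{4}$$
for $2<r<q_1<\infty$. The dual of Theorem 5, applied to each $\tau$ separately, gives (4) for $r=q_1=3/2$. Complex interpolation, with $r$ close to $2$ in the first estimate, yields (4) for $r=2$, $q_1=q$.

We prove by downward induction on $m$ that
$$\Big\|\big(\sum_\tau|T_{K_\tau}f_\tau|^2\big)^{1/2}\Big\|_q\lesssim\Big\|\big(\sum_\tau|f_\tau|^2\big)^{1/2}\Big\|_q. \tag{5}$$
Here $\tau$ has depth $m$, and $K_\tau$ is any finite intersection of the above half-planes with $\omega\in\Omega_\tau$. By the Marcinkiewicz–Zygmund theorem, (5) extends to $\ell_2$-valued $f_\tau$. For $m=n$ each $K_\tau$ is a half-plane of slope $\sigma_\tau$, and (5) follows from (E).

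Let $m<n$. Group the half-planes according to the sign and the number $i$ in (2), treating the slope $\sigma_\tau$ separately by (E). This writes $T_{K_\tau}$ as a product of $201$ operators. So we may assume that $K_\tau=\{\eta>\gamma_\tau(\xi)\}$, and that all its slopes in one interval $[2^{-k},2^{1-k})$ belong to one child $\tau'$. Let $K_{\tau'}$ be the intersection of the corresponding half-planes.

A rectangle $Q\in\mathcal Q_\tau$ with $A\neq A'$ lies in $K_\tau$. If $A=A'$, then $A\cap E=\emptyset$, and hence $Q\cap K_\tau=Q\cap K_{\tau'}$ for one child $\tau'$. Now (5) follows by applying, in turn, Theorem 5, the $\ell_2$-valued inequality (5) at depth $m+1$, and (4) with $r=2$. $\Diamond$

### Damped sums

We begin the proof of Theorem 5. The case $q=2$ is Plancherel's theorem. By real interpolation it suffices to consider $q>4$ and finitely many functions with $\sum|f_{\tau,Q}|^2\le1_X$, and to bound the left side by $C|X|^{1/q}$. After a dyadic dilation, $|X|\approx1$. After splitting into twelve sums, every rectangle has height $\ell_t$ for some $t$.

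Put $F_Q=T_Qf_{\tau,Q}$. By (E),
$$\|\mathcal S\|_r\lesssim1\quad(1<r<\infty),\qquad \mathcal S^2=\sum_{\tau,Q}|F_Q|^2. \tag{6}$$
Let $G^t$ be the sum of the $F_Q$ of height $\ell_t$. Choose $t_0<t_1$ so that, for all $\tau$, $G^t=0$ unless $t_0\le t<t_1$, and $\ell_{t_1}\ge\operatorname{diam}E$.

The construction involves large parameters $b,\Lambda,N,C_1$, which are chosen in this order. At time $t$ we write $\ell=\ell_t$ and $\ell'=\ell_{t+N}$.

A window $J$ of level $t$ is *active* if $\operatorname{dist}(c_J,E)\le2\ell$. For every window of level $t$ put
$$\pi_J(\rho)=\rho/s(c_J-2\ell-\rho).$$
The ratio $\pi_J(\rho)/\rho$ is nondecreasing and at least $10$. Suppose $F$ has spectrum in $\Sigma(\ell)$. Then $\psi_JF=0$ unless $J$ is active, and $|\zeta-c_J|\le3\ell$ on the spectrum of $\psi_JF$. So the $\xi$-projection of this spectrum has diameter at most $6\pi_J(\ell)$.

We define functions $F^t$ with spectrum in $\Sigma(\ell_t)$, starting with $F^t=0$ for $t\le t_0$. For a window $J$ of level $t$ write $F_J=\psi_JF^t$. For a window $I$ of level $t+N$, let $\mathcal N(I)$ be the set of active windows $J'$ of level $t$ with $80\ell'\le c_{J'}-c_I\le2b\ell'$. Set
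$$\vartheta_I=\sum_{J'\in\mathcal N(I)}\langle|F_{J'}|^2\rangle_\ell,\qquad \varkappa_I=\ell/s(c_I+20\ell').$$
Let $\vartheta_I^\sharp$ be the convolution of $\vartheta_I$ in $x$ with $\varkappa_I\omega^{(1)}(\varkappa_Ix)$. The spectrum of $\vartheta_I$ lies in $|\xi|\le6\varkappa_I$, so $\vartheta_I\lesssim\vartheta_I^\sharp$. Define
$$\alpha_I=c\,\vartheta_I\big\langle(1+\vartheta_I^\sharp)^{-1}\big\rangle^{(3)}_{\varkappa_I,\ell},\qquad
\beta_I=\big\langle\min(1,C_1\vartheta_I^\sharp)^2\big\rangle^{(3)}_{\varkappa_I,\ell},\qquad
\theta_I=1-(1-\alpha_I)(1-\beta_I),$$
where the absolute constant $c$ makes $\alpha_I\le1$. Then $0\le\theta_I\le1$ and
$$\theta_I\approx\alpha_I+\beta_I,\qquad \alpha_I\approx\frac{\vartheta_I}{1+\vartheta_I^\sharp},\qquad \beta_I\lesssim_{C_1}\min(1,\vartheta_I^\sharp)^2. \tag{7}$$
The functions $\theta_I$ and $1-\beta_I$ are $y$-tempered at scale $\ell$, with exponent $300$ and absolute constants. Since $\vartheta_I^\sharp$ is tempered,
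$$1-\beta_I\to0\ \text{ uniformly on }\{\vartheta_I^\sharp\ge1\}\ \text{ as } C_1\to\infty. \tag{8}$$
Finally, set
$$R_t=\sum_I\psi_I\theta_I\psi_I,\qquad F^{t+1}=F^t-R_tF^t+G^t.$$

The spectrum of $\theta_I$ lies in $|\xi|\le8\varkappa_I$, $|\eta|\le3\ell$. Below the height $c_I+20\ell'$, a shift of $\xi$ by $8\varkappa_I$ changes $\zeta$ by at most $8\ell$. Hence $\theta_I\psi_I$ takes functions with spectrum in $\Sigma(\ell)$ to functions with spectrum in $\Sigma(9\ell)$. Therefore $F^{t+1}$ has spectrum in $\Sigma(\ell_{t+1})$, as required. By construction,
$$\sum_QF_Q=F^{t_1}+\sum_{t<t_1}R_tF^t. \tag{9}$$

## 4. Energy estimate

A *mass* of level $t$ and width $\varkappa$ is a function $\mu=\lambda^r$, where $\lambda\ge0$ satisfies
$$\lambda(z')\le\lambda(z)\,(1+\varkappa|x-x'|)^{10}(1+\ell_t|y-y'|/\Lambda)^{10}. \tag{10}$$
The least majorant of $|h|$ satisfying (10) is denoted by $h^*$. We use two families of masses. A mass $P$ of level $t'$ has a *distance* $d(P,J)$ to each window $J$ of level $t\ge t'$.

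- *Located masses* have $r=3$. There is one mass $\mu_P$ for each active window $P$ of level $t'$. Its width is $\pi_P(10\ell_{t'})$, and
$$d(P,J)=\ell_{t'}+(|c_P-c_J|-2\ell_t)_+.$$
- *Scale masses* have $r=2$. There is one mass $\mu_{j,t'}$ for each $j$ with $2^j\ge\ell_{t'}$. Its width is $2^j$, and
$$d(P,J)=\ell_{t'}+\inf\{\rho>0:\pi_J(\rho)\ge2^j\}.$$

For either family and a window $J$ of level $t$, put $x_P=d(P,J)/\ell$ and
$$\nu_J=\sum_P\frac{\mu_P}{1+x_P},\qquad \dot\nu_J=\sum_P\frac{\mu_Px_P}{(1+x_P)^2},\qquad D_J=\nu_J^{1/r},\qquad B_J=\dot\nu_J\,\nu_J^{1/r-1}.$$
The sums run over the masses of levels $t_0,\dots,t$, and $B_J=0$ if $\nu_J=0$. Define $D_J^-$ like $D_J$, with $1+2x_P$ in place of $1+x_P$.

**Proposition 6.** *Let $1<p<2$, and let $b,\Lambda,N,C_1$ be sufficiently large, each in terms of $p,\Omega$ and the preceding parameters. Suppose located masses are given, and $V_0\in L_p$ satisfies $V_0^3\ge\sum_P\mu_P$ for every $\tau$. Then*
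$$\sum_{\tau,t}\Big(\sum_J\int|F_J|^2B_J+\sum_I\int\theta_I|\psi_IF^t|^2V_0\Big)+\sum_\tau\int|F^{t_1}|^2V_0\lesssim\|V_0\|_p,$$
*where $t_0\le t<t_1$.*

The proof is a telescoping argument of Bellman type. It requires three lemmas.

**Lemma 7.** *For either family of masses, the following statements hold with absolute constants.*

*(a) The functions $D_J,D_J^-,B_J$ are $y$-tempered at scale $\ell/\Lambda$, and*
$$B_J\le D_J,\qquad D_J-D_J^-\gtrsim B_J,\qquad |\partial_yD_J|+|\partial_yD_J^-|\lesssim\ell\Lambda^{-1}B_J.$$

*(b) If $\widehat J$ has level $t+1$ and $\psi_J\psi_{\widehat J}\ne0$, then $D^-_{\widehat J}\ge D_J$.*

*(c) There is $\widetilde D_J$ with spectrum in $|\xi|\le\pi_J(\ell)$ such that $|D_J-\widetilde D_J|\lesssim B_J$.*

**Proof.** By (10), $|\partial_y\mu_P|\lesssim\ell\Lambda^{-1}\min(1,x_P)\mu_P$. Together with the concavity of $\nu\mapsto\nu^{1/r}$, this gives (a).

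In (b), the interval $c_J+[-2\ell_t,2\ell_t]$ lies in $c_{\widehat J}+[-2\ell_{t+1},2\ell_{t+1}]$. Hence $d(P,\widehat J)\le d(P,J)$, and the claim follows.

For (c), form $\nu',D',B'$ from the masses with $x_P\le1/20$ only. Then $\nu_J-\nu'\lesssim\dot\nu_J$, so $D_J-D'\lesssim B_J$. Also $B'\lesssim B_J$. This is clear if $\nu'\ge\nu_J/2$, and otherwise $B_J\gtrsim D_J\ge B'$.

The definition of $d(P,J)$ shows that each retained mass has width at most $10x_P\pi_J(\ell)$. Therefore $|\partial_xD'|\lesssim\pi_J(\ell)B'$, and $B'$ is tempered at scale $(\pi_J(\ell),\ell)$. Take for $\widetilde D_J$ the convolution of $D'$ in $x$ with a Schwartz kernel of integral $1$ and spectrum in $|\xi|\le\pi_J(\ell)$. $\Diamond$

Let $\Pi_j$ be a smooth cutoff in $\xi$, equal to $1$ for $|\xi|\le2^j$ and to $0$ for $|\xi|\ge2^{j+1}$. Put $\Delta_j=\Pi_j-\Pi_{j-1}$.

We also need cutoffs in $\eta$. Take an even $\chi^0\in C_c^\infty(-1,1)$ with $\chi^0(0)=1$ whose kernel is nonnegative, and positive near $0$. Put $\epsilon_0=100\cdot2^{12}/b$ and $\chi=\chi^0+(1-\chi^0)\chi^1(\cdot/\epsilon_0)$, where $\chi^1$ is an even bump equal to $1$ on $[-1,1]$. Set $\chi_t=\chi(D_y/(b\ell_t))$. The symbol of $\chi_t-\chi_{t-1}$ is supported in $100\ell\le|\eta|\le b\ell$.

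For an active window $J$ of level $t$, let $2^{j_-}$ and $2^{j_+}$ be the least powers of two that are at least $\ell/s(c_J+10\ell)$ and $2b\ell/s(c_J-3\ell)$, respectively. For $V\in L_p$ put
$$\delta_J=(\Pi_{j_+}-\Pi_{j_-})(\chi_t-\chi_{t-1})V_\tau .$$

In the rest of this section constants may depend on $b$ and $\Lambda$. Dependence on later parameters is indicated.

**Lemma 8.** *For $0\le V_0\in L_p$ there is $V\ge V_0$ with $\|V\|_p\lesssim\|V_0\|_p$, $\mathcal MV\le2\|\mathcal M\|_pV$, and*
$$\sum_{\tau,t,J}|\delta_J|^2\lesssim V^2. \tag{11}$$
*Moreover, for each $\tau$ there are scale masses with $\sum_{j,t}\mu_{j,t}\lesssim V^2$ such that, whenever $2^j\ge\ell_t$,*
$$|\Delta_j\chi_tV|^2\le\sum_{t'\le t}\mu_{j,t'},\qquad
|\ell_t^{-1}\Pi_j\partial_y\chi_tV|^2+|\Pi_j(\chi_t-\chi_{t-1})V_\tau|^2\le\sum_{j'\le j}\mu_{j',t}. \tag{12}$$

**Proof.** It suffices to construct, for an arbitrary $V\in L_p$, masses satisfying (12) such that the function
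$$\Phi(V)=\sup_\tau\Big(\sum_{j,t}\mu_{j,t}\Big)^{1/2}+\Big(\sum_{\tau,t,J}|\delta_J|^2\Big)^{1/2}$$
has norm $O(\|V\|_p)$. Indeed, put $V^{(0)}=\mathcal RV_0$ and $V^{(i+1)}=c\,\mathcal R\Phi(V^{(i)})$, with $c$ so small that the norms are halved. Let $V=\sum_iV^{(i)}$, and add the corresponding functions $\lambda_{j,t}=\mu_{j,t}^{1/2}$. All claims then follow from Minkowski's inequality.

1) Fix $j$ and $t$. If $j_-<j\le j_+$, then $s(c_J+10\ell)\ge\ell2^{-j}$ and $s(c_J-3\ell)\le4b\ell2^{-j}$. So $c_J$ is within $10\ell$ of the interval, possibly degenerate, on which $s$ passes between these two values. This interval contains $O(1)$ points of $E$. Hence only $O(1)$ active windows have this property. Consequently, signed sums of the symbols defining the $\delta_J$ satisfy the condition in (A). By (E) and (3), the second term of $\Phi(V)$ has the required norm.

2) We construct masses for the part $V_\tau$ of $V$. Let $h_{j,t}$ be the function that equals $\sup|\Delta_j\chi_tV_\tau|$ on each dyadic cell of size $2^{-j}\times\ell_t^{-1}$. Set
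$$k_{j,t}^2=\max_{t'\le t}h_{j,t'}^2-\max_{t'<t}h_{j,t'}^2.$$
The function $k_{j,t}$ is constant on these cells, so $k_{j,t}^*\lesssim\mathcal M_\tau k_{j,t}$. Also $\sum_tk_{j,t}^2\lesssim(\mathcal M_\tau\Delta_jV_\tau)^2$. The functions $k_{j,t}^*$ serve for the first inequality in (12).

For the second inequality, do the same with $t$ fixed and $j$ running. The sum of the squared increments is then at most a constant times
$$(\mathcal M_\tau\ell_t^{-1}\partial_y\chi_tV_\tau)^2+(\mathcal M_\tau(\chi_t-\chi_{t-1})V_\tau)^2.$$
By (A), (E) and (3), all the resulting functions have norm $O(\|V\|_p)$ in $L_p(\ell_2)$, with summation over $\tau,j,t$.

3) Consider $V-V_\tau$, whose spectrum lies in $|\xi|\le4|\eta|$. Let $\Delta_i^\tau$ be smooth projections to the annuli $|(\xi,\eta)|\approx2^i$, with sum equal to the identity. Put
$$o_i^\tau(z)=\sup_{z'}|\Delta_i^\tau V(z')|\Big(1+\frac{2^i|z-z'|}{100b\Lambda}\Big)^{-10},\qquad O_\tau^2=\sum_i(o_i^\tau)^2.$$
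The contribution of $V-V_\tau$ to $\Delta_j\chi_tV$ and to $\ell_t^{-1}\Pi_j\partial_y\chi_tV$ is at most
$$\lambda_t'=C\sum_{2^i\le100b\ell_t}2^i\ell_t^{-1}o_i^\tau .$$
The first contribution vanishes unless $2^j\lesssim\ell_t$. The function $\lambda_t'$ satisfies (10), and we add it to $\lambda_{j,t}$ for these $O(1)$ values of $j$. Since $\sum_t\lambda_t'^2\lesssim O_\tau^2$, it remains to bound $\sup_\tau O_\tau$.

Let $\tau$ be a child of $\tau'$, with index $k$ in (2). In the coordinates of $\tau'$, the symbol of $\Delta_i^\tau$ is a bump supported where $|\xi|+2^k|\eta|\approx2^i$. On the spectrum of $V-V_{\tau'}$ this forces $|(\xi,\eta)|\approx2^{i-k}$. Moreover, $2^i|z|$ in the coordinates of $\tau$ dominates $2^{i-k}|z|$ in those of $\tau'$. So $V-V_{\tau'}$ contributes to $o_i^\tau$ at most $C\sum_{|l-i+k|\le C}o_l^{\tau'}$.

For $V_{\tau'}$, split the symbol into a part with $|\xi|\approx2^i$ and a part with $|\eta|\approx2^{i-k}$. Let $\Delta_l^y$ be the analogue of $\Delta_l$ in $\eta$. We obtain, in the coordinates of $\tau'$,
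$$O_\tau^2\lesssim O_{\tau'}^2+\sum_l\big((\mathcal M_{\tau'}\Delta_lV_{\tau'})^2+(\mathcal M_{\tau'}\Delta_l^yV_{\tau'})^2\big).$$
Iterate up to the root, where $\|O_\tau\|_p\lesssim\|V\|_p$ by Littlewood–Paley theory. Then (A), (E) and (3) finish the proof. $\Diamond$

By homogeneity we assume in Proposition 6 that $\|V_0\|_p=1$. Take $V$ from Lemma 8, and put
$$U=1+V,\qquad U_t=\chi_tU.$$
The $A_1$ constant of $U$ does not depend on $b$. The kernel of $\chi-\chi^0$ is $O(\epsilon_0^3(1+\epsilon_0|y|)^{-2})$. So, for large $b$, the positive kernel of $\chi^0$ dominates, and
$$U_t(x,y)\approx\langle U\rangle_\ell(x,y)\approx\operatorname*{ess\,inf}_{|y'-y|\le1/\ell}U(x,y').$$
It follows that $U_t$ is $y$-tempered at scale $\ell$ with exponent $1$, and is an $A_1$ weight in $x$. Also $U_{t-1}\approx U_t\lesssim U$ and $|\partial_yU_t|\lesssim\ell U_t$. If $h$ is $y$-tempered at scale $\ell$, then $\int hU\approx\int hU_t$.

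Until the end of this section, $D_J,D_J^-,B_J$ denote the sums of the corresponding functions for the two families. They are $y$-tempered and $O(U)$, hence $O(U_t)$. Let $C$ be fixed. For the scale masses we have $\dot\nu_J\lesssim U_tB_J$, and masses with $\ell\le d(P,J)\lesssim\ell$ enter $\dot\nu_J$ with coefficients bounded below. Thus (12) gives
$$|\ell^{-1}\Pi_j\partial_yU_t|^2+|\Pi_j(\chi_t-\chi_{t-1})V_\tau|^2\lesssim U_tB_J\qquad(\ell\le2^j\le\pi_J(C\ell)), \tag{13}$$
$$\sum_{\pi_J(\ell)<2^j\le\pi_J(C\ell)}|\Delta_jU_t|^2\lesssim U_tB_J. \tag{14}$$

With $J$ running over the windows of level $t$, define
$$\|H\|_t^2=\int|H|^2U_t,\qquad [H]_t^2=\sum_J\int|\psi_JH|^2B_J,\qquad \mathcal A=U_t-\varepsilon\sum_J\psi_JD_J\psi_J .$$
The small number $\varepsilon>0$ is chosen after $\Lambda$ and before $N$. By Lemma 3, $[H]_t\lesssim\|H\|_t$, and $\frac12\|H\|_t^2\le\langle\mathcal AH,H\rangle\le\|H\|_t^2$ for small $\varepsilon$.

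**Lemma 9.** *Let $I$ run over the windows of a level $t'\ge t$, and let the functions $H_I$ have spectra in $\Sigma(\ell_{t+1})$. Then*
$$\sum_I|\langle[\psi_I,\mathcal A]F^t,H_I\rangle|\lesssim\frac{\ell}{\ell_{t'}}\,[F^t]_t\Big(\sum_I\|H_I\|_t^2\Big)^{1/2}.$$
*The same holds with $U_t$ in place of $\mathcal A$.*

**Proof.** Suppose $|\partial_yh|\le\ell\rho$, where $\rho$ is $y$-tempered at scale $\ell$. The kernel of the commutator shows that $|[\psi_I,h]f|$ is at most $C\ell\ell_{t'}^{-1}\rho$ times a rapidly decaying average of $|f|$ in $y$.

Apply this to $h=D_J$ and $\rho=CB_J\lesssim(U_tB_J)^{1/2}$. Since $[\psi_I,\psi_JD_J\psi_J]=\psi_J[\psi_I,D_J]\psi_J$, the corresponding term is at most
$$C\ell\ell_{t'}^{-1}\Big(\int|F_J|^2B_J\Big)^{1/2}\|\psi_JH_I\|_t.$$

Next write $F^t=\sum_J\psi_JF_J$. In $\langle[\psi_I,U_t]\psi_JF_J,H_I\rangle$ we may replace $H_I$ by its smooth projection $\widetilde\psi_JH_I$ to $|\eta-c_J|\le2b\ell$. On the spectra of both functions we then have $|\zeta-c_J|\lesssim\ell$. So $U_t$ may be replaced by $\Pi_jU_t$ with $2^j\approx\pi_J(C\ell)$. By (13) we get the same bound as above, with $\widetilde\psi_J$ in place of $\psi_J$.

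In both cases each $J$ interacts with $O(1)$ windows $I$. The Cauchy–Schwarz and Bessel inequalities complete the proof. $\Diamond$

**Proof of Proposition 6.** Fix $\tau$ and set
$$\mathcal E_t=\int|F^t|^2U_{t-1}-\varepsilon\sum_J\int|F_J|^2D_J^-,\qquad \mathcal D_t=\sum_I\int\theta_I|\psi_IF^t|^2U_t .$$
Write $F=F^t$ and $G=G^t$. By Lemma 7(a), with an absolute constant $c_0>0$,
$$\langle\mathcal AF,F\rangle\le\mathcal E_t-c_0\varepsilon[F]_t^2+\int|F|^2(U_t-U_{t-1}). \tag{15}$$

1) *Interaction of two groups.* We show that for every $\varepsilon'>0$, if $C_1$ is large enough in terms of $\varepsilon'$ and $N$, then
$$\Big|\int|F|^2(U_t-U_{t-1})\Big|\le\varepsilon'\big(\mathcal D_{t-N}+[F]_t^2\big)+C_{N,\varepsilon'}\Big(\sum_{t'=t-N}^{t-1}\|G^{t'}\|_{t'}^2+\sum_J\int\frac{|\delta_J|^2}U\Big). \tag{16}$$

Expand $F=\sum_J\psi_J^2F$. Up to complex conjugation, only pairs of active windows with $98\ell\le c_{J'}-c_J\le(b+2)\ell$ contribute. The difference $(\xi,\eta)$ of a frequency from $J'$ and a frequency from $J$ satisfies
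$$\frac{7\ell}{s(c_J+10\ell)}\le\xi\le\frac{2b\ell}{s(c_J-3\ell)},\qquad |\eta|\le\xi/4.$$
So for this pair $U_t-U_{t-1}$ can be replaced by $\delta_J$. By (13),
$$|\delta_J|^2\lesssim U_t\min(B_J,B_{J'}). \tag{17}$$

Write $F=F^{\rm old}+F^{\rm new}$, where $F^{\rm old}=(1-R_{t-1})\cdots(1-R_{t-N})F^{t-N}$. By the Bessel inequalities,
$$\|F^{\rm new}\|_t^2\lesssim_N\sum_{t'=t-N}^{t-1}\|G^{t'}\|_{t'}^2.$$
By (17), the products containing $F^{\rm new}$ contribute $O(\|F^{\rm new}\|_t[F]_t+\|F^{\rm new}\|_t^2)$, which is acceptable.

In the rest of this step $I$ has level $t$, so that $\theta_I$ was defined at time $t-N$. Put $h_I^2=\langle|\psi_IF^{t-N}|^2\rangle_\ell^{(4)}$. We have $1-R_{t-N}=\sum_I\psi_I(1-\theta_I)\psi_I$, and
$$|\psi_I(1-\theta_I)\psi_IF^{t-N}|\lesssim(1-\beta_I)h_I.$$
The right side is $y$-tempered at scale $\ell$. The later operators $1-R_{t'}$ move $\eta$-frequencies by less than $\ell/2$ in total. Each acts on the above term through $O(1)$ windows, and so preserves its majorant up to a constant. Therefore
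$$|\psi_J^2F^{\rm old}|\lesssim_N\sum_{|c_I-c_J|\le2\ell}(1-\beta_I)h_I.$$
The same estimate for $J'$, together with the definition of $\mathcal N(I)$, shows that $|\psi_{J'}^2F^{\rm old}|^2\lesssim_N\vartheta_I$ for each $I$ in this sum.

We have to estimate $\mathcal P=(1-\beta_I)h_I|\psi_{J'}^2F^{\rm old}||\delta_J|$. Let $\varepsilon''>0$. Where $\vartheta_I^\sharp\le1$, (7) gives $\vartheta_I\lesssim\theta_I$, so
$$\mathcal P\le\varepsilon''\theta_Ih_I^2U+C_{N,\varepsilon''}|\delta_J|^2/U.$$
Where $\vartheta_I^\sharp>1$, (8) and (17) give, for large $C_1$,
$$\mathcal P\le\varepsilon''\big(\theta_Ih_I^2U+|\psi_{J'}^2F^{\rm old}|^2B_{J'}\big).$$
By temperedness,
$$\sum_I\int\theta_Ih_I^2U\lesssim_N\mathcal D_{t-N}. \tag{18}$$
Also $[F^{\rm old}]_t\le[F]_t+C\|F^{\rm new}\|_t$. Each window belongs to $O(1)$ pairs. Taking $\varepsilon''$ small, we obtain (16).

2) *Damping.* Now $I$ has level $t+N$. Lemma 3 with $\rho=1/U_t$ and duality give
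$$\|R_tF\|_t^2\le(1+C2^{-12N})\mathcal D_t.$$
By Lemma 9,
$$\langle\mathcal AF,R_tF\rangle=\sum_I\langle\mathcal A\psi_IF,\theta_I\psi_IF\rangle+O\big(2^{-12N}[F]_t\mathcal D_t^{1/2}\big).$$
The Bessel inequalities with the weights $\theta_IU_t$ and $U_t/\theta_I$ show that the sum on the right equals $(1+O(\varepsilon))\mathcal D_t$. Hence, for small $\varepsilon$ and large $N$,
$$\langle\mathcal A(F-R_tF),F-R_tF\rangle\le\langle\mathcal AF,F\rangle-\tfrac12\mathcal D_t+C2^{-24N}[F]_t^2. \tag{19}$$

3) *New pieces.* We claim that
$$|\langle\mathcal AF,G\rangle|\lesssim[F]_t\|G\|_t. \tag{20}$$
Put $G_J=\psi_JG$. By Lemma 9 for $U_t$, with $t'=t$, it is enough to estimate $\sum_J\int F_J\overline{G_J}(U_t-\varepsilon D_J)$.

Let $J$ be active, and take $e\in E$ with $|c_J-e|\le2\ell$. On the spectrum of $G_J$ we have $|\eta-e|\le3\ell$, so $|\zeta-e|\ge1000\ell$. Since $\zeta\le\eta+\ell$ there, it follows that $\zeta\le c_J-998\ell$. Thus the $\xi$-frequencies of $F_J\overline{G_J}$ lie between $995\pi_J(\ell)$ and $\pi_J(C\ell)$.

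Consequently $D_J$ can be replaced by $D_J-\widetilde D_J$, which is $O((U_tB_J)^{1/2})$ by Lemma 7(c). Likewise $U_t$ can be replaced by $\sum_j\Delta_jU_t$, where $400\pi_J(\ell)\le2^j\le\pi_J(C'\ell)$. The functions $F_J\Delta_jU_t$ have $\xi$-spectra in dyadic annuli with a common centre. The Littlewood–Paley inequality in $x$ with the $A_2$ weight $1/U_t$, and (14), give
$$\int\Big|F_J\sum_j\Delta_jU_t\Big|^2U_t^{-1}\lesssim\int|F_J|^2B_J.$$
The Cauchy–Schwarz and Bessel inequalities yield (20).

Combining (19) and (20), we get
$$\langle\mathcal AF^{t+1},F^{t+1}\rangle\le\langle\mathcal AF,F\rangle-\tfrac13\mathcal D_t+(\varepsilon^2+C2^{-24N})[F]_t^2+C_\varepsilon\|G\|_t^2. \tag{21}$$

4) *Change of windows.* By Lemma 7(b),
$$\sum_{J,\widehat J}\int|\psi_J\psi_{\widehat J}F^{t+1}|^2\big(D^-_{\widehat J}-D_J\big)\ge0.$$
Use Lemma 3 and Lemma 7(a) to sum over $J$ in the first term and over $\widehat J$ in the second. With an absolute constant $C_0$, this gives
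$$\mathcal E_{t+1}\le\langle\mathcal AF^{t+1},F^{t+1}\rangle+C_0\varepsilon\Lambda^{-1}\big([F^{t+1}]_t^2+[F^{t+1}]_{t+1}^2\big). \tag{22}$$
Here $[F^{t+1}]_t^2\le2[F]_t^2+C(\mathcal D_t+\|G\|_t^2)$.

5) *Summation.* Take $\Lambda\ge100C_0/c_0$. Then choose $\varepsilon$ small, $N$ large, $\varepsilon'=\varepsilon^2$, and $C_1$ large. Add (15), (16), (21) and (22) over $t_0\le t<t_1$. The positive multiples of $\mathcal D_t$ and $[F^t]_t^2$ are absorbed by the negative ones. At the ends we have $\mathcal E_{t_0}=0$ and $\mathcal E_{t_1}-c_0\varepsilon[F^{t_1}]_{t_1}^2\gtrsim\|F^{t_1}\|_{t_1}^2$. With all parameters now fixed, we obtain
$$\sum_t\big([F^t]_t^2+\mathcal D_t\big)+\|F^{t_1}\|_{t_1}^2\lesssim\sum_t\|G^t\|_t^2+\sum_{t,J}\int\frac{|\delta_J|^2}U .$$

A horizontal strip of height $\ell$ meets $O(1)$ rectangles of height $\ell$. So the Bessel inequalities give $\sum_t\|G^t\|_t^2\lesssim\sum_Q\int|F_Q|^2U$. Sum over $\tau$. By (6) and (11), the right side is at most a constant times
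$$\int\mathcal S^2(1+V)+\int\frac{V^2}{1+V}\le\|\mathcal S\|_2^2+\|\mathcal S\|_{2p'}^2\|V\|_p+\|V\|_p^p\lesssim1.$$
Finally, (18) shows that $\sum_I\int\theta_I|\psi_IF^t|^2U\lesssim\mathcal D_t$. The $\eta$-spectrum of $F^{t_1}$ has diameter $O(\ell_{t_1})$, so $\int|F^{t_1}|^2U\lesssim\|F^{t_1}\|_{t_1}^2$. Since $U\ge V_0$, the proposition follows. $\Diamond$

## 5. Estimate of the removed parts

**Proof of Theorem 5.** Recall that $q>4$. Put $p=q'$ and $p_2=(q/2)'$, and define $p_1$ by $1/p_1=2/(3p)+1/3$. All three exponents lie in $(1,2)$. Fix $b,\Lambda,N,C_1$ so that Proposition 6 holds for each of them. From now on constants may depend on these parameters.

Proposition 6 with exponent $p_2$ and zero located masses gives, by duality,
$$\Big\|\big(\sum_\tau|F^{t_1}|^2\big)^{1/2}\Big\|_q\lesssim1.$$
By (9) and (7), it remains to prove that
$$\sum_{\tau,t,I}\int(\vartheta_I+\beta_I)\,|\psi_IF^t|\,|g_I|\lesssim1,\qquad g_I=\psi_Ig_\tau, \tag{23}$$
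whenever $\|(\sum|g_\tau|^2)^{1/2}\|_p=1$.

Let $v=\mathcal R\big((\sum_\tau(W_\tau g_\tau)^2)^{1/2}\big)$. Then $\|v\|_p\lesssim1$ by Lemma 4, and $|g_I|\le v$. For a window $J$ of level $t$ write $\langle h\rangle_J=\langle h\rangle_{\pi_J(10\ell),\ell}$. Partition the plane into *$J$-cells* of size $\pi_J(10\ell)^{-1}\times\ell^{-1}$. Since $\mathcal Mv\lesssim v$, the function $\langle v\rangle_J$ is $O(v)$ and is tempered with exponent $1$.

1) *Construction of the located masses.* For an active window $J$ of level $t$ put
$$f_{J,J'}^2=\langle|F_{J'}|^2\rangle_J,\qquad u_J^2=\sum_{0\le c_{J'}-c_J\le3b\ell'}f_{J,J'}^2,\qquad a_J=u_J\langle v\rangle_J,$$
where $J'$ has level $t$. We define the masses by induction on $t$. Let $n_J$ be the sum of the masses $\mu_P$ of levels below $t$ with
$$c_J-10\ell\le c_P\le c_J+4b\ell'.$$
These masses have width at most $\pi_J(10\ell)$. So $n_J$, like $a_J$, is constant up to a bounded factor on each $J$-cell. Also $\langle v\rangle_P\lesssim\langle v\rangle_J$ for these $P$, because $\mathcal Mv\lesssim v$.

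Let $X_J$ be the union of the $J$-cells that contain a point where $a_J^3>n_J$. Set $\mu_J=((a_J1_{X_J})^*)^3$. Then
$$a_J^3\le n_J+\mu_J\ \text{ everywhere},\qquad n_J\lesssim a_J^3\le\mu_J\ \text{ on }X_J. \tag{24}$$

In this section $B_J$ refers to these masses. We use the following observation three times. Suppose $m_1$ is a sum of masses with $\ell\le d(P,J')\lesssim\ell$, and $m_2$ is a sum of masses that includes all those with $d(P,J')<\ell$. Then $\dot\nu_{J'}\gtrsim m_1$ and $\nu_{J'}\le m_2+2\dot\nu_{J'}$. Hence $B_{J'}\gtrsim m_1(m_1+m_2)^{-2/3}$. If all these masses occur in $n_J+\mu_J$, the last function is tempered at the scale of $J$ with exponent $50$, and therefore
$$\int f_{J,J'}^2\,m_1(m_1+m_2)^{-2/3}\lesssim\int|F_{J'}|^2B_{J'}. \tag{25}$$

2) *Size of the masses.* Put
$$Y=\sum_{\tau,t,J}\int|F_J|^2B_J,\qquad H=\sum_{\tau,P}\mu_P\langle v\rangle_P^{-3}\,v.$$
The number $Y$ is finite, since there are finitely many terms and $F_J\in L_r$ for all $r\ge2$. Estimate $\mu_J$ cell by cell, and use (24) and (25) with $m_1=\mu_J$, $m_2=n_J$. This gives
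$$\int H\lesssim\sum_{\tau,t,J}\int_{X_J}a_J^3\langle v\rangle_J^{-2}=\sum_{\tau,t,J}\int_{X_J}u_J^2a_J\lesssim Y.$$
Since $\sum_{\tau,P}\mu_P\lesssim v^2H$, Proposition 6 with exponent $p_1$ and Hölder's inequality yield
$$Y\lesssim\|v^{2/3}H^{1/3}\|_{p_1}\lesssim Y^{1/3}.$$
Thus
$$Y+\int H\lesssim1. \tag{26}$$

For a window $I$ of level $t+N$ put
$$Z_I=\sum_{5\ell'\le c_P-c_I\le10b\ell'}\mu_P\langle v\rangle_P^{-3}.$$
Change the order of summation and use the definition of $W_\tau$ with $c=c_P$. We get
$$\sum_{\tau,t,I}\int Z_I\frac{|g_I|^2}v\le\int H\lesssim1. \tag{27}$$

3) *The terms with $\beta_I$.* By (7) and (24),
$$\beta_I\lesssim(\vartheta_I^\sharp)^{3/2}\lesssim\sum_{J'\in\mathcal N(I)}u_{J'}^3\le\sum_{J'\in\mathcal N(I)}\frac{n_{J'}+\mu_{J'}}{\langle v\rangle_{J'}^3}\lesssim Z_I.$$
Hence
$$\beta_I|\psi_IF^t||g_I|\lesssim\theta_I|\psi_IF^t|^2v+Z_I|g_I|^2/v.$$
The sum of the integrals is $O(1)$, by Proposition 6 with $V_0=v$ and zero located masses, and by (27).

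4) *The terms with $\vartheta_I$.* We have
$$\vartheta_I|\psi_IF^t|\lesssim\sum f_{J,J'}^2f_{J,J}.$$
The sum runs over the $O(1)$ pairs of active windows of level $t$ with $|c_J-c_I|\le2\ell'$ and $J'\in\mathcal N(I)$. Fix such a pair. Write $n_J+\mu_J=n^-+n^+$, where $n^-$ contains the masses with $c_P\le c_J+20\ell'$. On each $J$-cell, either $n^-\gtrsim n^+$ or $n^+\gtrsim n^-$.

On cells of the first kind we have
$$f_{J,J'}^2f_{J,J}|g_I|\le f_{J,J'}^2u_Jv.$$
After integration over a cell, $v$ may be replaced by $\langle v\rangle_J$, and $a_J\lesssim(n^-)^{1/3}$ by (24). Apply (25) with $m_1=n^-$, $m_2=n^+$. These cells contribute $O(\int|F_{J'}|^2B_{J'})$.

On cells of the second kind we have
$$f_{J,J'}^2f_{J,J}|g_I|\le u_J^2f_{J,J}|g_I|\le f_{J,J}^2u_Jv+u_J^3|g_I|^2/v,$$
and $a_J^3\lesssim n^+$. Apply (25) to the window $J$ itself, with $m_1=n^+$, $m_2=n^-$. The first term on the right contributes $O(\int|F_J|^2B_J)$. In the second term, $u_J^3\lesssim n^+\langle v\rangle_J^{-3}\lesssim Z_I$.

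By (26) and (27), the sum of all these contributions is $O(1)$. This proves (23), and hence Theorems 5 and 1. $\Diamond$

## 6. Differential and falsified expansions

Let $\mathfrak A$ be the algebra of subsets of $\mathbb R^2$ generated by the convex sets of Theorem 1. For $S\in\mathfrak A$, the operator $T_S$ is bounded in $L_p$, $1<p<\infty$.

**Proposition 10.** *Let $1<p<\infty$, let $S\in\mathfrak A$ be bounded, and let $\widehat\varphi=\theta1_S$ with $\theta\in C^\infty$. Then the inequalities (1) hold.*

**Proof.** We have $\varphi=T_S\Phi$ for a Schwartz function $\Phi$, and (1) is well known for $\Phi$. It remains to note that $T_S$ is bounded, self-adjoint, and commutes with shifts. $\Diamond$

Let $M$ be a dilation matrix, and put $\mathcal V_j=T_{M^{*j}S}L_p$.

**Theorem 11.** *Let $1<p<\infty$. Suppose*

*(a) $S\in\mathfrak A$ is bounded, and the sets $S+k$, $k\in\mathbb Z^2$, are disjoint up to null sets;*

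*(b) $L$ is a differential operator with constant coefficients whose symbol $P$ has no zeros on $\overline S$;*

*(c) $\widehat\varphi=1_S/P$.*

*Then every $f\in\mathcal V_j$ satisfies*
$$f=\sum_{k\in\mathbb Z^2}L\big(f(M^{-j}\cdot)\big)(-k)\,\varphi(M^j\cdot+k),$$
*and the series converges unconditionally in $L_p$.*

**Proof.** A change of variable reduces the claim to $j=0$. For $f\in\mathcal V_0$ we have $Lf(-k)=\langle f,\Phi(\cdot+k)\rangle$ with a Schwartz function $\Phi$. By Proposition 10, the series converges unconditionally and defines a bounded operator on $\mathcal V_0$.

Let $f=T_Sg$, where $g$ is a Schwartz function. The numbers $Lf(-k)$ are the Fourier coefficients of the periodization of $P\widehat f$. So the Fourier transform of the series is $\widehat\varphi\sum_l(P\widehat f)(\cdot+l)$, which equals $\widehat f$ by (a) and (c). Such functions $f$ are dense in $\mathcal V_0$. $\Diamond$

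Following [11], let $\widetilde\varphi$ be the expectation of the normalized indicator of a disc with centre $0$ and random radius. We assume that the radius lies between two positive constants. The falsified samples of $f$ are
$$c_{jk}(f)=\int f\big(M^{-j}(u-k)\big)\widetilde\varphi(u)\,du.$$

**Theorem 12.** *Let $1<p<\infty$, and let $S$ be as in Theorem 11. Suppose $\widehat{\widetilde\varphi}$ has no zeros on $\overline S$, and $\widehat\varphi=1_S/\widehat{\widetilde\varphi}$. Then for every $f\in L_p$*
$$\operatorname{dist}_{L_p}(f,\mathcal V_j)\le\Big\|f-\sum_{k\in\mathbb Z^2}c_{jk}(f)\varphi(M^j\cdot+k)\Big\|_p\le C\operatorname{dist}_{L_p}(f,\mathcal V_j),$$
*where $C$ does not depend on $f$, $j$ and $M$.*

**Proof.** Again let $j=0$. Since $\widetilde\varphi$ is bounded and compactly supported, the map $f\mapsto(c_{0k}(f))_k$ is bounded from $L_p$ to $\ell_p$. By Proposition 10, the expansion is a bounded operator from $L_p$ to $\mathcal V_0$. The argument of Theorem 11, with $P=\widehat{\widetilde\varphi}$, shows that it is the identity on $\mathcal V_0$. Both inequalities follow. $\Diamond$

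## 7. Examples

**I.** Let $c_{jk}$ be arbitrary real numbers, and set
$$K=\{\xi:\ \xi_2\ge(2^{-j}+2^{-k})\xi_1+c_{jk}\ \text{ for all } j,k\ge1\}.$$
By Theorem 1, the norm of $T_K$ in $L_p$, $1<p<\infty$, is bounded by a constant depending only on $p$. $\Diamond$

**II.** Let $\gamma$ be a Lipschitz convex function on $[-\frac12,\frac12]$ whose derivative takes values in a set of finite order. The set
$$S=\{\xi:\ |\xi_1|<\tfrac12,\ \gamma(\xi_1)\le\xi_2<\gamma(\xi_1)+1\}$$
belongs to $\mathfrak A$ and is a fundamental domain for $\mathbb Z^2$. So Theorem 11 gives a sampling theorem in $L_p$ at the critical rate. If the graph of $\gamma$ is replaced by a semicircle, stable sampling fails for every $p\ne2$ (see [15]). $\Diamond$

**III.** Let $K$ be a compact set as in Theorem 1, with the origin in its interior. For each $R$, the set $\mathbb Z^2\cap RK$ is cut out by a polygon with sides in the directions $\Omega$ and with no lattice points on its boundary. By de Leeuw's transference theorem, the partial sums $\sum_{k\in RK}\widehat f(k)e^{2\pi i(k,x)}$ are uniformly bounded operators in $L_p(\mathbb T^2)$. Hence they converge to $f$ as $R\to\infty$ for every $f\in L_p(\mathbb T^2)$, $1<p<\infty$. $\Diamond$
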